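# The determinant of a random sign matrix has no large atom except at zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Xi_n$ be an $n\times n$ matrix of independent uniform signs. We prove that
$$\max_{x\ne0}\mathbb P(\det\Xi_n=x)=\frac{2^n}{\sqrt{n!}}\,e^{O(n^{0.98})}.$$
This proves Vu's determinant conjecture in a sharper form. It also gives a superexponential lower bound on the number of values of the determinant, and bounds on its digits at every depth.

## 1. Introduction

Let $\Xi_n$ and $M_n$ be uniformly random $n\times n$ matrices with entries in $\{\pm1\}$ and $\{0,1\}$ respectively. Their determinants vanish with probability at least $2^{-n}$. Kalai suggested that every nonzero value should be far less likely. Vu made this precise [V, §6].

> **Conjecture (Vu).** For every $x\neq0$, $\ \mathbb P(\det\Xi_n=x)\le n^{-(1/2+o(1))n}$.

**Previous results.** The best upper bound recorded in [V] is exponential and goes back to Kahn, Komlós and Szemerédi [KKS]. I know of no superexponential bound. There are now sharp results on singularity [Ti, HSW] and on the least singular value [HC, G]. They concern events containing $\{\det=0\}$, so they cannot go below $2^{-n}$.

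Vu also states the much weaker conjecture that the determinant takes superexponentially many values. The best lower bound I know is Shah's $\Omega(2^n/n)$ [S]. Ingram and Razborov ask for $\Omega(2^n)$ [IR, Problem 2].

**Theorem 1.** For $A=\Xi_n$ and for $A=M_n$,
$$\max_{x\ne0}\mathbb P(\det A=x)=\frac{2^n}{\sqrt{n!}}\exp\big(O(n^{0.98})\big).$$

Throughout, put $h=\frac12\log n!-n\log2$.

**Corollary 2.**

1. Each of $\det\Xi_n$ and $\det M_n$ takes at least $e^{h-O(n^{0.98})}=n^{(1/2-o(1))n}$ values.
2. Fix a base $b\geq 2$, and prescribe any $j$ of the lowest $\lfloor h/\log b\rfloor$ digits. The probability that $|\det M_n|$ is nonzero and has these digits is at most $b^{-j}e^{O(n^{0.98})}$.

The exponent $1/2$ in part 1 is optimal, by Hadamard's inequality.

**Method.** Corollary 2(2) is in the spirit of the work of Bradinoff and Duits [BD] on the digits of the characteristic polynomial of the circular $\beta$-ensemble. Their key point is that weak information, such as a central limit theorem, does not control digits. It must be upgraded to a statement in total variation, which they obtain from the product structure of the determinant.

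For discrete matrices there is no product formula, and the total variation distance to any continuous law is $1$. We proceed by steps that add one row and one column. We upgrade entropy bounds to near-invariance, in total variation, under translations. The upgrade uses the entropy methods of Gowers, Green, Manners and Tao [GGMT] and Raghavan [R].

We condition on $|\det M_n|=|x|$, mark about $n^{3/4}$ coordinate vectors, and study their linear relations modulo most of the rows. Section 5 shows that these relations have entropy nearly $h$ per mark, essentially the maximum possible. Section 6 shows that a large atom would make their entropy smaller than this.

## 2. Notation and three lemmas

We take $n$ large and set
$$k=\lceil n^{0.025}\rceil,\quad s=k\lceil n^{0.675}\rceil\asymp n^{0.7},\quad K=\lceil n^{0.75}\rceil,\quad L=\lceil n^{0.8}\rceil,\quad N=n+s.$$
The letter $C$ denotes absolute constants. We write $X\lesssim Y$ for $X\le C(\log n)^CY$, and $\tilde O(Y)$ for a quantity whose absolute value is $\lesssim Y$.

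Entropy and mutual information are denoted by $H$ and $I$. For finitely supported random variables in an abelian group, the Ruzsa distance is
$$d(U,V)=H(U'-V')-\tfrac12H(U)-\tfrac12H(V),$$
where $U',V'$ are independent copies. It is nonnegative, symmetric and translation invariant, and it satisfies the triangle inequality. Moreover $|H(U)-H(V)|\le2d(U,V)$ and $d(U,-V)\le3d(U,V)$; see [Ta, GGMT].

We use the entropic Balog–Szemerédi–Gowers inequality [GGMT, Lemma A.2]. For possibly dependent $U,V$ with sum $Y$, it states that
$$\mathbb E_{y\sim Y}\,d\big((U|Y=y),(V|Y=y)\big)\le 3I(U;V)+2H(Y)-H(U)-H(V).\tag{1}$$

We also use the following standard facts.

* **Odlyzko's bound.** Over any field, a subspace of dimension $d$ contains at most $2^d$ vectors with entries in $\{0,1\}$.
* **Hanson–Wright** [RV]. If $\xi$ is a uniform sign vector, $P$ is an orthogonal projection of rank $q$, and $0<\theta\le1$, then $\mathbb P(||P\xi|^2-q|>\theta q)\le2e^{-\theta^2q/C}$.
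* **Minkowski's second theorem.** A lattice of rank $d$ contains $d$ independent vectors whose lengths have product at most $d^{d}$ times its covolume.
* **Duality.** If $\mathcal F$ is a primitive sublattice of a full-rank lattice $\mathcal L$, then $\operatorname{covol}\mathcal F=\operatorname{covol}\mathcal L\cdot\operatorname{covol}(\mathcal L^*\cap\mathcal F^\perp)$.

**Lemma 3.** Let $\mathcal A\subset\{0,1\}^m$ have density $2^{-\tau}$. There are a set $D$ of at most $\tau$ coordinates and a homomorphism $\psi:\mathbb Z^m\to\mathbb Z^D$, equal to the identity on $\mathbb Z^D$, such that for every $l$,
$$\psi(e_l)\in\{0,\pm1\}^D,\qquad e_l-\psi(e_l)\in\mathcal A-\mathcal A.$$

*Proof.* Let $D$ be maximal such that no two distinct elements of $\mathcal A$ agree outside $D$. Then $|\mathcal A|\le2^{m-|D|}$. For $l\notin D$, two distinct elements agree outside $D\cup\{l\}$, and they must differ at $l$. Take their difference to be $e_l-\psi(e_l)$. ∎

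The next lemma is the upgrade to total variation. Its proof follows Raghavan [R, §§3–4], who adapts the minimization argument of [GGMT].

**Lemma 4.** Let $B$ be a finitely supported random variable in an abelian group, with $H(B)\le n^3$. Put $\delta=d(B,B)+1$. There are a finitely supported random variable $U$ and a nonnegative, even, subadditive function $\|\cdot\|$ on the group, with $\|0\|=0$, such that
$$H(B-U)-H(U)\lesssim\delta\quad\text{for $U$ independent of $B$},$$
$$\mathbb P(\|U\|>n^{-20})\le n^{-20},\qquad \log\#\{v:\|v\|\le n^{-10}\}\le H(B)+\tilde O(\delta).$$

*Proof.* Let $m\in[n^{100},2n^{100})$ be a power of two, and let $\eta=1/\log_2m$. Choose finitely supported $U,V$ that minimize
$$d(U,V)+\eta\, d(B,U)+\eta\, d(B,V)$$
to within $1/m$. Comparison with the pair $(B,B)$ gives $d(U,V)\le3\delta$ and $d(B,U)\lesssim\delta$. This proves the first assertion. It also gives $H(U)\le H(B)+\tilde O(\delta)$.

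Let $S_i=U_1+\dots+U_i$ and $T_i=V_1+\dots+V_i$ be sums of independent copies, and put
$$g(i)=H(S_i)-H(U)+H(T_i)-H(V).$$
By the chain rule,
$$H(S_{i-1}-T_{i-1})+H(U_i-V_i)\ge H(S_i-T_i)+H(U_i-V_i\mid S_i,T_i).$$
Also $H(S_{i-1})+H(U)=H(S_i)+H(U_i|S_i)$, and likewise for $V$. Hence
$$d(S_i,T_i)-d(S_{i-1},T_{i-1})\le d(U,V)-\mathbb E\,d\big((U_i|S_i),(V_i|T_i)\big).\tag2$$
Since conditioning reduces entropy,
$$\mathbb E\,d(B,(U_i|S_i))\le d(B,U)+\tfrac12I(U_i;S_i),\qquad I(U_i;S_i)=H(S_i)-H(S_{i-1}).$$
By near-minimality, the right side of (2) is therefore at most $1/m+\frac\eta2(g(i)-g(i-1))$. Summing gives $d(S_j,T_j)\le4\delta+\frac\eta2g(j)$ for $j\le m$. Consequently
$$g(2j)-g(j)=d(S_j,-S_j)+d(T_j,-T_j)\le12\,d(S_j,T_j)\le48\delta+6\eta g(j).$$
Iterating $1/\eta$ times gives $g(m)\lesssim\delta\lesssim n^3$.

Thus some $A=S_j$ with $j<m$ satisfies $I(A+U;U)\le n^{-96}$, where $U$ is independent of $A$. Moreover $H(A)\le H(B)+\tilde O(\delta)$. Define
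$$\|v\|=d_{TV}(A+v,A).$$
Pinsker's inequality gives $\mathbb E_{u\sim U}\,d_{TV}(A+u,A+U)\le n^{-48}$. After translating $U$ by a suitable constant, we get $\mathbb E\|U\|\le2n^{-48}$. The second assertion follows.

Finally, let $\mathcal S=\{a:\mathbb P(A=a)\ge e^{-H(A)-1}\}$. Markov's inequality gives $\mathbb P(A\in\mathcal S)\ge1/(H(A)+1)\ge 2n^{-4}$. So $\|v\|\le n^{-10}$ implies $\mathbb P(A+v\in\mathcal S)\ge n^{-4}$. Since $\sum_v\mathbb P(A+v\in\mathcal S)=|\mathcal S|\le e^{H(A)+1}$, the last assertion follows. ∎

The third lemma is a crude but uniform version of the count of integer matrices with given determinant (compare [DRS]). It requires the determinant to be nonzero.

**Lemma 5.** Let $C_1,\dots,C_k\ge1$ have product $P$, and let $\Delta\ge1$. Consider integer $k\times k$ matrices with $|\det|=\Delta$ whose $j$th column has entries bounded by $C_j$ in absolute value. Their number is at most $(2k)^{O(k^2)}P^{k-1}\log(2P)$.

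*Proof.* We may assume $\Delta\le k!P$. By Hermite normal form, the number of left $GL_k(\mathbb Z)$-orbits is
$$\sum_{d_1\cdots d_k=\Delta}\prod_jd_j^{\,j-1}\le2^k\Delta^{k-1}(1+\log\Delta).$$
Divide column $j$ by $C_j$. The resulting matrices $X$ have entries in $[-1,1]$, and $|\det X|=\delta:=\Delta/P$.

Let $\mathcal U$ be the set of real matrices within $1/(10k^2)$ of the identity in every entry. For $X$ in one orbit, the sets $\mathcal UX$ are disjoint, because the only integer matrix in $\mathcal U^{-1}\mathcal U$ is the identity. Each has volume $(5k^2)^{-k^2}\delta^k$. Each lies in the set of matrices with entries in $[-2,2]$ and $|\det|\le2\delta$.

The latter set has volume at most $e^{O(k^2)}\delta$, by comparison with Gaussian measure. Indeed, the absolute determinant of a Gaussian matrix is a product of independent chi variables $\chi_1\cdots\chi_k$, where $\mathbb P(\chi_1\le t)\le t$ and $\mathbb E\chi_j^{-1}\le2$ for $j\ge2$.

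Each orbit therefore contributes at most $(2k)^{O(k^2)}(P/\Delta)^{k-1}$ matrices. Multiply by the number of orbits. ∎

## 3. Heights of rectangular submatrices

Extend $M=M_n$ to a uniformly random $N\times N$ zero-one matrix $\widetilde M$ by adding $s$ *auxiliary* rows and $s$ *auxiliary* columns. The rows and columns of $M$ keep the labels $1,\dots,n$.

For a matrix $A$ with $a$ rows, let $\sigma_1,\dots,\sigma_a$ be the square roots of the eigenvalues of $AA^T$, in decreasing order. Put
$$\Phi(A)=\sum_i\log\max(\sigma_i,n^{-6}).$$
If $A$ is an integer matrix of full row rank, also put
$$\Psi(A)=\sum_i\log_+(n^{-6}/\sigma_i),\qquad Q(A)=\mathbb Z^a/(\text{lattice generated by the columns}).$$
The *height* $\operatorname{ht}A$ is the covolume of the integer kernel of $A$. The saturation of the row lattice has covolume $\sqrt{\det AA^T}/|Q(A)|$, so duality gives
$$\log\operatorname{ht}A=\Phi(A)-\Psi(A)-\log|Q(A)|.$$
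The *excess* of $A$ is its number of columns minus its number of rows.

Call $A=[A_0\,|\,E]$ *admissible* if both of the following hold.

* $A_0$ is a submatrix of $\widetilde M$ or $\widetilde M^T$ with at least $n-2L$ rows and at least $n-2L$ columns.
* Either $E$ is empty, or $E$ has $k$ columns, entries in $\{0,\pm1\}$, at most $s$ nonzero rows, and $k$ rows that form a signed permutation matrix.

**Proposition 6.** The following event $\mathcal G$ has probability at least $1-n^{-2n}$.

1. Every square submatrix of $\widetilde M$ has corank at most $s/4$.
2. Every admissible $A$ has $\Phi(A)=h+\tilde O(L)$.
3. Every admissible $A$ of full row rank and excess $\ell\ge k$ has $\Psi(A)+\log|Q(A)|\lesssim n/\ell$.

In particular, on $\mathcal G$ the matrices in part 3 satisfy
$$\log\operatorname{ht}A=h+\tilde O(L+n/\ell).\tag3$$

*Proof.* There are only $e^{O(n)}$ choices of index sets and of $E$. All failure probabilities below are small enough for a union bound over these choices.

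**Part 1.** If the corank is $q$, then $q$ columns lie in the span of the others, and this span has codimension $q$. By Odlyzko's bound, the probability is at most $2^N2^{-q^2}$. This suffices because $s^2\asymp n^{1.4}$.

**Part 2.** Take the first $n-L$ rows of the sign matrix $2M-\mathbf 1\mathbf 1^T$. Repeatedly delete a row at distance less than $1$ from the span of the other remaining rows.

Fix a sequence of deletions and expose its rows in reverse order. By Hanson–Wright, each deletion has conditional probability at most $2e^{-L/C}$. So, outside probability $e^{-n^{1.1}/C}$, there are at most $n^{0.3}$ deletions.

Call the resulting matrix $A'$. The sum of its inverse squared singular values equals the sum of the inverse squared distances from each row to the span of the others. Hence its singular values are at least $n^{-1/2}$.

Next, fix any subset of the first $n-L$ rows and expose it in order. Call a row exceptional if its squared distance from the span of its predecessors differs from the codimension of that span by a relative amount greater than $n^{-0.2}$. This has conditional probability at most $2e^{-n^{0.4}/C}$. Outside probability $e^{-n^{1.1}/C}$, no subset has more than $n^{0.7}$ exceptional rows.

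The successive distances in $A'$ lie in $[1,\sqrt n]$, and their product is the product of the singular values. It follows that $\Phi(A'/2)=h+\tilde O(L)$.

Any admissible matrix is obtained from $A'/2$ by one rank-one perturbation and $O(L)$ insertions or deletions of rows and columns. By interlacing, each operation changes $\Phi$ by $O(\log n)$.

**Part 3.** Put $u=n\log^2n/\ell$. Let $A'$ be any fixed $\{0,\pm1\}$-matrix of full row rank, with $a\le N$ rows. Let $z$ be uniform in $\{0,1\}^a$. We first prove two estimates, for a large constant $C_0$.

*(i) With probability at least $1-e^{-u}$, there is no positive integer $o\le e^u$ such that $oz=0$ in $Q(A')$ and $|oQ(A')|>n^{C_0u}$.*

Suppose $\mathbb P(oz=0)\ge e^{-2u}$. Apply Lemma 3 to this set of vectors $z$, obtaining $|D|\le3u$. Then $ov=o\psi(v)$ in $Q(A')$ for all $v$. So $v\mapsto ov$ maps $\mathbb Z^D$ onto $oQ(A')$ and kills the $\psi$-images of the columns of $A'$. These images span $\mathbb Q^D$ and have entries bounded by $N$. Hence $|oQ(A')|\le N^{2|D|}\le n^{C_0u}$. A union bound over $o$ proves (i).

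*(ii) If $\Psi(A')>C_0u\log n$, then $\mathbb P(z=A'v\text{ for some real }v\text{ with }|v|\le n^2)\le e^{-u}$.*

Suppose the probability is larger, and apply Lemma 3 with $|D|\le2u$. Each $w_l=e_l-\psi(e_l)$ equals $A'v_l$ for some $|v_l|\le2n^2$. Choose $|D|$ columns of $A'$ whose $\psi$-images form a nonsingular integer matrix $G$.

Let $T$ be the square matrix whose columns are the $w_l$ for $l\notin D$, together with these images. Since $\psi(y)=y-\sum_l y_lw_l$, we have $T=A'V$ with $\|V\|_{op}\le n^4$. Also $T=P\operatorname{diag}(\mathrm{Id},G)$, where $P$ has columns $w_l$ for $l\notin D$ and $e_l$ for $l\in D$. Here $\|P^{-1}\|_{op}\le n^2$.

Thus $\sigma_i(A')\ge n^{-6}\sigma_i(\operatorname{diag}(\mathrm{Id},G))$. As $|\det G|\ge1$,
$$\Psi(A')\le\sum_i\log_+\frac1{\sigma_i(G)}\le\sum_i\log_+\sigma_i(G)\le2|D|\log N.$$
This is a contradiction, which proves (ii).

*The bound on $\Psi$.* Suppose $\Psi(A)>C_0u\log n$. A nonzero kernel vector $(v,t)$ of $[A_0|E]$ has $|t|\le|A_0v|\le N|v|$. The column of $A_0$ corresponding to the largest $|v_i|$ is therefore a combination of the other columns, with coefficient norm at most $n^2$. Delete it. This preserves full row rank and does not decrease $\Psi$.

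Repeat this $\lfloor\ell/2\rfloor$ times. Exposing the deleted columns in reverse order and using (ii), we see that the probability is at most $(Ne^{-u})^{\lfloor\ell/2\rfloor}\le e^{-n\log^2n/4}$.

*The bound on $Q$.* By Odlyzko's bound, the following holds outside probability $e^{-nk/C}$:

> $(*)$ For every prime $p\le n^n$, every submatrix of $\widetilde M$ or $\widetilde M^T$ with at least $0.9n$ rows and at most $n/2$ columns has kernel of dimension less than $k/4$ over $\mathbb F_p$.

Assume $(*)$, and suppose $|Q(A)|>n^{4C_0u}$. Hadamard's inequality gives $|Q|\le n^n$ for all the matrices that occur below.

For a column $i$ of $A_0$, let $o_i$ be the gcd of the $i$th coordinates of all integer kernel vectors of $A$. Let $p$ divide $|Q(A)|$. The integer kernel reduces modulo $p$ to a space of dimension at least $k/2$. This space projects injectively to the $A_0$-coordinates, because $E$ contains a signed permutation matrix. Its image is killed by the rows on which $E$ vanishes. By $(*)$, more than $n/2$ indices $i$ satisfy $p\nmid o_i$.

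Average over $i$, weighting each $p$ by the logarithm of the order of the $p$-part of $Q(A)$. We obtain an $i$ with $o_i\ne0$ and $|o_iQ(A)|\ge|Q(A)|^{1/4}$.

Delete column $i$, obtaining a matrix $A'$ of full row rank. The deleted column has order $o_i$ in $Q(A')$, and the quotient by it is $Q(A)$. Thus
$$|Q(A')|=o_i|Q(A)|,\qquad |o_iQ(A')|>n^{C_0u}.$$

We can repeat this $\lfloor\ell/2\rfloor$ times, since the excess stays at least $k/2$. At most $n\log n/u=\ell/\log n$ of the deletions have $o_i>e^u$. So at least $\ell/3$ deleted columns violate the conclusion of (i). Exposing them in reverse order bounds the probability by $(2N)^\ell e^{-u\ell/3}\le e^{-n\log^2n/4}$. ∎

## 4. Marks and their relations

Fix $x\ne0$, and let $\rho=\mathbb P(|\det M|=|x|)$. We may assume $\rho\ge n^{-n}$. Set
$$\Omega=\{|\det M|=|x|\}\cap\mathcal G,\qquad \Lambda=-\log\mathbb P(\Omega)\le\log(2/\rho)\le2n\log n.$$
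Our goal is to prove
$$h-\Lambda\lesssim n^{0.975}.\tag4$$

In Sections 4–6, **$\widetilde M$ is uniform on $\Omega$**. This law is invariant under transposition and under permutations of the columns $1,\dots,n$. Its entropy is $N^2\log2-\Lambda$.

We consider quadruples $(r,c,r',c')$ of integers in $[n-2L,n]$ with
$$\max(r,c)\le\min(r',c'),\qquad r'-r\le 3K,\qquad c'-c\le3K.$$
Let $A$ be the submatrix of $\widetilde M$ consisting of the auxiliary rows and rows $1,\dots,r'$, restricted to the auxiliary columns and columns $1,\dots,c'$. Write $m=s+c'$ for its number of columns.

Rows $1,\dots,r$ and columns $1,\dots,c$ are called *core*. All other rows and columns of $A$ are *marked*. The *marks* are the marked rows, together with the vectors $e_j\in\mathbb Z^m$ for marked columns $j$. There are $O(K)$ of them.

Let $Z\subset\mathbb Q^{\rm marks}$ be the space of linear relations among the marks, modulo the span of the core rows. Define
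$$f(r,c,r',c')=H(Z).$$

If the marks span $\mathbb Q^m/(\text{core rows})$, this quotient is canonically $\mathbb Q^{\rm marks}/Z$. In that case let $\varphi:\mathbb Z^m\to\mathbb Q^{\rm marks}/Z$ be the quotient map. Otherwise put $\varphi=0$.

Call the outcome *regular* if the marks span and the core rows are independent. The marks span exactly when the core columns of $A$ are independent. By Proposition 6(1), the kernel of these columns before the auxiliary rows are added has dimension at most $s/4$. A uniformly random extra row reduces a nonzero kernel with probability at least $1/2$. Our law is at most twice the law conditioned only on $|\det M|=|x|$, and under that law the auxiliary entries are independent and uniform.

The same argument applies to the transpose. So irregular outcomes have probability $O(e^{-s/8})$. By Fano's inequality they affect our entropy identities by $O(n^{-10})$, which we absorb in the other error terms.

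**Coordinates.** By a fixed rule, choose independent vectors $v_1,\dots,v_S$ in the integer kernel of the core rows, as in Minkowski's theorem, where $S$ is the rank of this kernel. Let $T_i$ be the least power of two that is at least $N|v_i|$. Put
$$\hat y=(y\cdot v_i)_{i\le S},\qquad \mathcal T=\mathbb Z^S\cap\prod_i[-T_i,T_i].$$
Then $\hat y\in\mathcal T$ for every zero-one vector $y$, and the hats of the marks determine $Z$. Since $\sum_i\log_2T_i=O(n\log n)$, we have
$$\log|\mathcal T|\lesssim n,\qquad H(\mathcal T)\lesssim n,\qquad f\lesssim Kn.\tag5$$

**Lemma 7.**

1. $f(r,c,r',c')=f(c,r,c',r')$.
2. The elements $\varphi(y)$, for $y\in\{0,\pm1\}^m$, lie in a set that depends only on $Z$ and has size at most $\exp(\tilde O(n^{1.05}))$.

*Proof.* We have
$$Z=\{(u_{\rm marked},-(u^TA)_{\rm marked}):(u^TA)_{\rm core}=0\},$$
$$Z^\perp=\{((Av)_{\rm marked},v_{\rm marked}):(Av)_{\rm core}=0\}.$$
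Up to signs and the order of coordinates, $Z^\perp$ is the relation space of $A^T$. Part 1 follows from transposition invariance.

For part 2 we may assume that the marks span. Let $\mathcal L$ be the lattice they generate in $\mathbb Q^{\rm marks}/Z$. The transpose of the matrix of core columns is admissible, has full row rank, and has excess at least $s$. By Proposition 6(3), there is a deterministic $R=\exp(\tilde O(n/s))$ such that:

* $q\varphi(y)\in\mathcal L$ for some positive integer $q\le R$, by the bound on $Q$;
* $\varphi(y)$ is a real combination of the marks with coefficients of $\ell^1$-norm at most $R$, by the bound on $\Psi$.

Choose $S=O(K)$ marks that form a basis of maximal volume. This choice depends only on $Z$. By Cramer's rule, every mark has coordinates in $[-1,1]$ in this basis.

The chosen marks, together with a maximal independent set of core rows, form a nonsingular zero-one matrix. So they generate a sublattice of index at most $n^n$ in $\mathcal L$. There are therefore at most $R\,n^n(R(2R+1))^S$ possibilities for $\varphi(y)$. Finally, $Kn/s\asymp n^{1.05}$. ∎

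## 5. The relations have nearly maximal entropy

Expose the auxiliary entries first, and then expose $M$ row by row, from left to right. Put
$$\kappa_{ij}=\log2-H(M_{ij}\mid\text{earlier entries}).$$
Then $\kappa_{ij}\ge0$ and $\sum\kappa_{ij}\le\Lambda$.

For a quadruple $(r,c,r',c')$, define
$$\alpha=f(r,c-1,r',c')-f(r,c,r',c'),\qquad \beta(c)=f(r,c,r'+1,c')-f(r,c,r',c').$$
Let $y$ be row $r'+1$, restricted to the columns of $A$. Up to negligible errors,
$$\alpha=H(\varphi(e_c)|Z),\qquad\beta(c)=H(\varphi(y)|Z),\qquad\beta(c)-\beta(c-1)=I(\varphi(y);\varphi(e_c)|Z).\tag6$$
Thus $\alpha$ is the entropy of a new coordinate mark, and $\beta(c)$ is that of a new row mark. Put
$$\gamma=\beta(c)-\alpha,\qquad \varepsilon=(\log n)^{C_1}\Big(K+\beta(c)-\beta(c-1)+n^{1.05}\sqrt{\kappa_{r'+1,c}}\Big),$$
where $C_1$ is a large constant.

**Lemma 8.** We have $\gamma+\varepsilon\ge0$ and $h-\alpha\lesssim\gamma+\varepsilon+L$.

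*Proof.* **Step 1: flipping one entry.** For $1\le l\le c$, set
$$B_l=(2y_l-1)\varphi(e_l),\qquad B=B_c,\qquad Y=\sum_{l=1}^cy_l\varphi(e_l),\qquad Y'=Y-B.$$
Given $Z$ and the $O(K)$ marked entries of $y$, the variables $Y$ and $\varphi(y)$ determine each other. So (6) gives
$$H(Y|Z)=\beta(c)+O(K),\qquad H(B|Z)=\alpha+O(1),\qquad I(Y;B|Z)=o(\varepsilon).$$

The variables $Z$, $\varphi(e_c)$ and $\sum_{1\le l<c}y_l\varphi(e_l)$ depend only on entries exposed before $y_c$. Flipping $y_c$ sends $(Z,Y,B)$ to $(Z,Y',-B)$. By Pinsker's inequality, these two triples are within $\sqrt{2\kappa_{r'+1,c}}$ in total variation.

Couple them optimally given $Z$, and apply Fano's inequality with Lemma 7(2). This gives
$$H(Y'|Z)=H(Y|Z)+o(\varepsilon),\qquad I(Y';B|Z)=o(\varepsilon).$$
Since $H(Y'|Z)\ge H(Y'|Y,Z)=H(B|Z)-I(Y;B|Z)$, we get $\gamma\ge-\varepsilon$.

**Step 2: small doubling.** Apply (1), conditionally on $Z$, to $B+Y'=Y$. The averaged right side is at most $\gamma+\varepsilon$.

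Let $W=(Z,Y)$. Given $W$, the variable $Y'$ is a translate of $-B$. By the triangle inequality, $\delta_W:=1+d((B|W),(B|W))$ satisfies
$$\mathbb E\delta_W\le1+2(\gamma+\varepsilon).\tag7$$

For each value of $W$, apply Lemma 4 to the conditional law of $B$. This gives a variable $U$ and a function $\|\cdot\|$, both depending on $W$. Permuting the core columns preserves $W$, so all the $B_l$ have the same conditional law.

Given $W$, take copies $U_1,\dots,U_c$ of $U$, independent of each other and of $\widetilde M$. Put $R_l=B_l-U_l$. Let $\chi$ be the indicator that the outcome is regular and that $\|U_l\|\le n^{-20}$ for every $l$. Then $\mathbb E\chi\ge1-n^{-18}$.

Let $\mathcal D=(W,R_1,\dots,R_c,y,\chi)$. By subadditivity, (5), and Lemmas 4 and 7,
$$I(\widetilde M;\mathcal D)\le H(W)+\sum_l\big(H(R_l|W)-H(U_l|W)\big)+O(n)\lesssim n(K+\mathbb E\delta_W).\tag8$$

**Step 3: the core rows.** The data $\mathcal D$ determine the homomorphism
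$$\lambda(z)=\sum_{l=1}^cz_l(2y_l-1)R_l+\sum_{j\text{ marked}}z_j\varphi(e_j).$$
If $\chi=1$, then $\|\varphi(z)-\lambda(z)\|\le n^{-19}$ for all $z\in\{0,1\}^m$. Since $\varphi$ kills the core rows, all $r$ of them then belong to the set
$$\mathcal A=\{z\in\{0,1\}^m:\|\lambda(z)\|\le n^{-19}\},$$
which is determined by $\mathcal D$. Write its density as $2^{-\tau}$.

The core rows have joint entropy at least $rm\log2-\Lambda$. Given $\mathcal D$, their entropy is at most $r(m-\mathbb E\chi\tau)\log2$. Hence (8) gives
$$\mathbb E\chi\tau\lesssim K+\mathbb E\delta_W.\tag9$$

**Step 4: counting lattice points.** Suppose $\chi=1$, and apply Lemma 3 to $\mathcal A$. Every $z\in\mathcal A$ has $\|\varphi(z)\|\le2n^{-19}$. So every integer vector $v$ with entries bounded by $2N$ satisfies
$$\|\varphi(v)-\varphi(\psi v)\|\le2N^2\cdot4n^{-19}\le n^{-10}.$$
There are at most $(5N^2)^\tau$ possible values of $\psi v$. By Lemma 4, the number of distinct values $\varphi(v)$ is at most
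$$\exp\big(H_W(B)+\tilde O(\delta_W+\tau)\big),\tag{10}$$
where $H_W(B)$ is the entropy of the conditional law of $B$.

On the other hand, let $\mathcal H$ be the height of the matrix of core rows. Its excess is at least $s$, so $\log\mathcal H=h+\tilde O(L)$ by (3). The orthogonal projection of $\mathbb Z^m$ to its real kernel is a lattice of covolume $1/\mathcal H$.

Some translate of a unit cube contains at least $\mathcal H$ points of this lattice. Taking differences, we find at least $\mathcal H$ points of length at most $\sqrt N$. After subtracting an integer combination of the core rows, each has an integer preimage with entries bounded by $2N$. These preimages have distinct images under $\varphi$.

So (10) is at least $\mathcal H$. Take logarithms, multiply by $\chi$, and take expectations. The result follows from (7), (9) and $H(B|W)\le\alpha+O(1)$. ∎

**Proposition 9.** There are integers $a\in[s,2s)$ and $b\in[K,2K)$ such that
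$$f(n-a,n-b,n,n)\ge bh-\tilde O(Kn^{0.95}).$$

*Proof.* Let $\langle\cdot\rangle$ denote the average over these $a$ and $b$, and put $f_t=\langle f(t-a,t-b,t,t)\rangle$. The definition of $\gamma$ and Lemma 7(1) give
$$\gamma(r,c+1,t,t)=f(r,c+1,t+1,t)-f(r,c,t,t),$$
$$\gamma(c+1,r+1,t,t+1)=f(r+1,c+1,t+1,t+1)-f(r,c+1,t+1,t).$$
Take $r=t-a$ and $c=t-b$, with $n-L\le t<n$. Call these two quantities $\gamma_1,\gamma_2$, and call their error terms $\varepsilon_1,\varepsilon_2$. Then
$$f_{t+1}-f_t=\langle\gamma_1+\gamma_2\rangle.\tag{11}$$

We first average the errors over $t,a,b$. The differences of $\beta$ telescope, in $b$ for $\varepsilon_1$ and in $a$ for $\varepsilon_2$. (This is the familiar pinning argument.) Since $0\le\beta\lesssim n^{1.05}$, they contribute $\tilde O(n^{1.05}/s)$.

In each case, the index of $\kappa$ is uniform on a set of at least $Ls$ positions. By Cauchy–Schwarz, these terms contribute $\tilde O(n^{1.05}\sqrt{\Lambda/(Ls)})=\tilde O(n^{0.8})$. Therefore
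$$\frac1L\sum_t\langle\varepsilon_1+\varepsilon_2\rangle\lesssim n^{0.8}.\tag{12}$$

Sum (11) over $t$, and use (5), (12) and $\gamma_2\ge-\varepsilon_2$. We find a value of $t$ with
$$\langle\gamma_1+\varepsilon_1\rangle\lesssim Kn/L+n^{0.8}\lesssim n^{0.95}.$$

By (6) and exchangeability of the core columns, $\alpha$ does not increase as more columns are marked, up to negligible errors. Hence
$$f(t-a,t-b,t,t)\ge b\,\alpha(t-a,t-b+1,t,t)-1.$$
Lemma 8 now gives $f_t\ge\langle b\rangle h-\tilde O(Kn^{0.95})$.

Finally, (11), (12) and $\gamma_i\ge-\varepsilon_i$ give $f_n\ge f_t-\tilde O(Ln^{0.8})$. Since $Ln^{0.8}\le Kn^{0.95}$, some pair $(a,b)$ has the required property. ∎

## 6. A large atom lowers the entropy

**Proposition 10.** Let $a\in[s,2s)$ and $b\in[K,2K)$. There is an integer $p$ with $K/2\le pk\le b$ such that
$$f(n-a,n-b,n,n)\le\tilde O(sn)+p\big(kh+\Lambda-h+\tilde O(n^{0.975})\big).$$

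*Proof.* The core rows are independent because $M$ is invertible, so $S=a+s$. We use the coordinates of Section 4. By (3),
$$\log|\mathcal T|\le h+\tilde O(L).\tag{13}$$

**Step 1: a nearly uniform cell.** Let $I_0$ be the last $s$ rows of $M$. Divide the bottom right $s\times s$ corner of $M$ into $k\times k$ cells. Order the cells one vertical strip at a time. Expose all entries outside this corner, and then expose the cells in order.

By the chain rule, some cell $\Gamma$ has conditional entropy at least $k^2\log2-\Lambda k^2/s^2$. Let $J$ be its set of columns. Let $J_1$ be the set of columns in later strips, and let $F$ be the set of positions in later cells. Thus $F\subset I_0\times(J\cup J_1)$, and $F$ is disjoint from $\Gamma$.

Let $\omega$ denote all entries outside $F$. Let $\omega'$ be obtained from $\omega$ by flipping the $k$ diagonal entries of $\Gamma$. By Pinsker's inequality,
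$$d_{TV}(\omega,\omega')\le\sqrt{2\Lambda k^2/s^2}\le n^{-0.1}.\tag{14}$$
By invariance under column permutations, (14) also holds if $J$ is replaced by any other $k$ columns of $M$ outside $J_1$, with $\Gamma$ and $F$ moved accordingly.

Split the last $b$ columns, apart from $J_1$ and fewer than $k$ leftover columns, into $p$ blocks of size $k$. Then $K/2\le pk\le b$. Let $\mathcal W$ consist of:

* the box $\mathcal T$ and the hats of all marked rows;
* the $\hat e_j$ for the auxiliary columns, the columns in $J_1$, and the leftover columns;
* the entries in $I_0\times J_1$.

Then $H(\mathcal W)\lesssim sn$. Together with the remaining $\hat e_j$, these data determine $Z$. It therefore suffices to prove, for each block $J$, that
$$H\big((\hat e_j)_{j\in J}\mid\mathcal W\big)\le kh+\Lambda-h+\tilde O(n^{0.975}).\tag{15}$$

**Step 2: a second matrix in $\Omega$.** Call an assignment of the entries outside $F$ *rich* if at least a fraction $e^{-\Lambda}/n$ of the fillings of $F$ complete it to an element of $\Omega$. The assignment $\omega$ is rich with probability at least $1-1/n$. By (14), $\omega'$ is rich with probability at least $1-2n^{-0.1}$.

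If $\omega'$ is rich, let $\Theta$ be a uniformly chosen filling that completes it to a matrix $\widetilde M'\in\Omega$. Otherwise put $\Theta=*$.

Compare the conditional law of $\Theta$ with the measure that puts mass $1/2$ on $*$ and spreads mass $1/2$ uniformly over all fillings. The likelihood ratio is at most $2ne^\Lambda$, so
$$I(\Theta;\widetilde M)\le\Lambda+\log(2n).\tag{16}$$

Let $\mathcal W'$ consist of $\mathcal W$, the $sk$ entries in $I_0\times J$, and $\Theta$.

**Claim.** For each possible value of $\mathcal W'$ with $\Theta\ne*$, the number of possible tuples $(\hat e_j)_{j\in J}$ is at most $|\mathcal T|^k\exp(-h+\tilde O(n^{0.975}))$.

The claim implies (15). Indeed, by (16), passing from $\mathcal W$ to $\mathcal W'$ reduces the conditional entropy by at most $sk\log 2+\Lambda+\log(2n)$. If $\Theta=*$, we use the trivial bound $|\mathcal T|^k$, which costs at most an additional $2n^{-0.1}h$. Then apply (13).

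**Step 3: a determinant equation.** Fix a value of $\mathcal W'$ as in the claim. Let $y_i$ and $y_i'$, for $n-a<i\le n$, be the rows of $\widetilde M$ and $\widetilde M'$.

The difference $M'-M$ is determined by $\mathcal W'$. Let $E$ be its restriction to the columns $J$. It is supported on the rows $I_0$. On the rows $i_j$ of $\Gamma$, for $j\in J$, it is diagonal with entries $\pm1$. We have
$$\hat y_i'=(\text{known vector})+\sum_{j\in J}E_{ij}\hat e_j.$$

Put $z_j=\hat y'_{i_j}\in\mathcal T$. The $z_j$ determine the $\hat e_j$, so it is enough to count them. For each of the other $a-k$ rows, the vector
$$\hat y_i'-\sum_{j\in J}E_{ij}E_{i_jj}z_j$$
is known. These vectors and the $s$ auxiliary $\hat e_j$ form a list $g_1,\dots,g_{S-k}$ of known vectors. The $i$th coordinate of each is bounded by $(k+1)T_i$.

The determinant of the hats of $S$ vectors is a fixed nonzero multiple of the determinant formed by those vectors and the core rows. This is because both are nonzero top-degree alternating forms on the quotient by the core rows. The two matrices have the same core rows, and $|\det M'|=|\det M|\ne0$. Hence
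$$|\det(g_1,\dots,g_{S-k},(z_j)_{j\in J})|=\big|\det\big((\hat e_j)_{j\text{ auxiliary}},(\hat y_i)_{n-a<i\le n}\big)\big|.\tag{17}$$
The right side is a known nonzero number.

**Step 4: counting its solutions.** Let $\mathcal U$ be the rank-$k$ lattice of vectors $u\in\mathbb Z^S$ orthogonal to all the $g_i$. Give it the norm $|u|_*=(\sum_iu_i^2T_i^2)^{1/2}$, and let $\nu$ be its covolume. Choose independent $u_1,\dots,u_k\in\mathcal U$ with $\prod_l|u_l|_*\le k^k\nu$.

By (17), the integer matrix $(u_l\cdot z_j)_{j,l}$ has a prescribed nonzero absolute determinant. Its $l$th column is bounded by $\sqrt S|u_l|_*$. By Lemma 5, there are at most $n^{O(kS)}\nu^{k-1}$ such matrices.

Next we bound the fibres of $z\mapsto(u_l\cdot z)_l$ on $\mathcal T$. Divide coordinate $i$ by $T_i$. Each fibre becomes the intersection of $[-1,1]^S$ with a coset of a lattice of rank $S-k$. By duality, this lattice has covolume $\nu/\prod_iT_i$. It contains the rescaled $g_i$, which are independent and have length at most $(k+1)\sqrt S$. Its Voronoi cell therefore has diameter $n^{O(1)}$.

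Comparing volumes, each fibre has at most $n^{O(S)}|\mathcal T|/\nu$ points. The number of solutions of (17) is thus at most
$$n^{O(kS)}|\mathcal T|^k/\nu.\tag{18}$$

It remains to bound $\nu$ from below. Take any pair $\widetilde M,\widetilde M'$ that realizes our value of $\mathcal W'$. For $u\in\mathcal U$, put $w=\sum_iu_iv_i$. This integer vector has length at most $\sqrt S|u|_*$. It is orthogonal to the core rows, and it vanishes on the auxiliary columns.

Put $t_j=E_{i_jj}\,(y'_{i_j}\cdot w)$. The remaining conditions $u\cdot g_i=0$ say that $M'w=Et$. So $u_1,\dots,u_k$ give $k$ independent integer kernel vectors $(w,-t)$ of $[M'|E]$, and
$$\operatorname{ht}[M'|E]\le n^{O(k)}\nu.$$
The matrix $[M'|E]$ is admissible for $\widetilde M'\in\mathcal G$. It has full row rank and excess $k$. By (3), $\log\nu\ge h-\tilde O(n^{0.975})$. Substituting in (18) proves the claim. ∎

## 7. Proofs of the main results

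**Proof of Theorem 1.** Combine Propositions 9 and 10, using $pk\le b$ and $sn\asymp Kn^{0.95}$. We obtain
$$p(h-\Lambda)\lesssim Kn^{0.95}+pn^{0.975}.$$
Since $K/p\le2k$, this proves (4). As $\Lambda\le\log(2/\rho)$,
$$\mathbb P(|\det M_n|=|x|)\le\exp\big(-h+\tilde O(n^{0.975})\big),$$
uniformly in $x\ne0$.

To pass to signs, normalize the first row and column of $\Xi_{n+1}$ to consist of ones, and subtract the first row from the others. This shows that $|\det\Xi_{n+1}|$ has the same law as $2^n|\det M_n|$. The upper bound for $\Xi_n$ follows.

For the lower bound, $\mathbb E(\det\Xi_n)^2=n!$, and $\mathbb P(\det\Xi_n=0)=o(1)$ by [KKS]. So $0<|\det\Xi_n|\le2\sqrt{n!}$ with probability at least $1/2$. This range contains at most $2^{3-n}\sqrt{n!}$ multiples of $2^{n-1}$. One of them has probability at least $2^{n-4}/\sqrt{n!}$. The lower bound for $M_n$ follows from the same identity in law. ∎

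**Proof of Corollary 2.** The nonzero values have total probability $1-o(1)$, so part 1 follows from Theorem 1.

For part 2, Proposition 6(2) gives $|\det M_n|\le e^{\Phi(M_n)}\le R:=e^{h+n^{0.9}}$ outside probability $n^{-2n}$. At most $2Rb^{-j}$ integers in $[1,R]$ have the prescribed digits. Sum the bound of Theorem 1 over these integers and their negatives, and use $n^{-2n}\le e^{-h}\le b^{-j}$. ∎
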